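\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Le}{\mathsf P}
\newcommand{\dv}{\operatorname{div}}
\newenvironment{pf}{\par\smallskip\noindent\textbf{Proof:}\ }{\hfill$\square$\par\medskip}

\title{Eulerian Chaos in Stochastic Electroconvection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

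\begin{abstract}
We study the two-dimensional stochastic electroconvection model with an applied potential, non-degenerate additive noise and no body force. We prove that its top Lyapunov exponent is positive, and as large as we please, when the potential and the noise are strong and the viscosity is large enough. No Galerkin truncation is made, and the profile of the potential can be any trigonometric polynomial that is not one-dimensional. We also prove that the exponent is negative for weak noise.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A conducting film with surface charge density $q$ and velocity $u$ is described on the torus $\TT^2=[0,2\pi]^2$ by the system
\begin{equation}\label{model}
\begin{cases}
dq+u\cdot\na q\,dt+\Lambda q\,dt=A\Delta\Phi\,dt+A\sigma\,dW^q,\\
du+u\cdot\na u\,dt-\nu\Delta u\,dt+\na p\,dt=-q\,(Rq+A\na\Phi)\,dt+A\sigma\,dW^u,\\
\na\cdot u=0.
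\end{cases}
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$, $R=\na\Lambda^{-1}$, and $q$ has mean zero. The applied potential is $A\Phi$, with $\Phi$ smooth, and the electric field is $-Rq-A\na\Phi$. The parameter $A\ge1$ measures the strength of the voltage and of the noise, and $\sigma\in(0,1]$ is the ratio of the noise to the voltage. The unit of time is the charge relaxation time, so the viscosity $\nu\ge1$ plays the role of a Prandtl number.

The noise acts on every Fourier mode. Let $(e_j)$ be the real orthonormal Fourier basis of the space of pairs $(q,u)$, including the two constant velocity fields. Let $k_j$ be the wave vector of $e_j$, and write $[k]=\max(1,|k|)$. We take
\begin{equation}\label{noise}
W=(W^q,W^u)=\sum_j b_je_jW_j,\qquad \sum_j[k_j]^{10}b_j^2<\infty,\qquad b_j\ge c\,[k_j]^{-\gamma}
\end{equation}
for some $c,\gamma>0$, where the $W_j$ are independent standard Brownian motions. We assume that the potential is not one-dimensional:
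\begin{equation}\label{twod}
e\cdot\na\Phi\not\equiv0\qquad\text{for every } e\in\RR^2\setminus\{0\}.
\end{equation}
If \eqref{twod} fails, one component of the mean velocity is a Brownian motion, and there is no invariant probability measure.

The deterministic model was studied in \cite{CEIV,AI1}. Abdo and Ignatova \cite{AI2} introduced the stochastic model, proved that it is well posed, and constructed an invariant measure when $\Phi=0$. With Glatt-Holtz \cite{AGI} they proved uniqueness of that measure when enough modes are forced. These results describe the law of the solution, but they do not say whether individual solutions are stable or chaotic. Electroconvecting films do become turbulent in the laboratory \cite{TDM}. In the model, the question is the sign of the top Lyapunov exponent
\begin{equation}\label{lyap}
\lambda_1=\lim_{t\to\infty}\frac1t\log\|J_{0,t}\|_{L^2\to L^2},
\end{equation}
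where $J_{0,t}$ is the solution operator of \eqref{model} linearized along the stationary solution. The inequality $\lambda_1>0$ is called Eulerian chaos.

Our main result, Theorem \ref{main}, is that \eqref{model} is chaotic. For every trigonometric polynomial $\Phi$ obeying \eqref{twod} and every noise obeying \eqref{noise}, there is $\sigma_0>0$ such that, for each $\sigma\in(0,\sigma_0]$, the invariant measure exists and is unique, and
\begin{equation}\label{headline}
\lim_{A\to\infty}\ \liminf_{\nu\to\infty}\ \lambda_1=+\infty.
\end{equation}
The result is stable under small smooth perturbations of $\Phi$. Theorem \ref{weak} shows that $\lambda_1<0$ when $A$ and $\nu$ are fixed and $\sigma$ is small. The model therefore passes from order to chaos as the noise increases. The mechanism is electrical: the film is so viscous that it moves almost rigidly, and it swings irregularly in the applied field. Our thresholds are not explicit, and we do not treat the limit $A\to\infty$ at fixed viscosity.

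The proof has two parts. In the formal limit $\nu=\infty$, the mean velocity and the charge modes present in $\Phi$ solve a closed finite-dimensional system. We show that this system is chaotic for large $A$. For this we use two ideas of Bedrossian, Blumenthal and Punshon-Smith \cite{BBP}, namely their Fisher information identity and the shear produced by a scaling symmetry, and we apply them to covectors.

The main difficulty is the return to finite $\nu$. Lyapunov exponents need not be lower semicontinuous, even for random matrices \cite{K}. Here the limiting linearization has an infinite-dimensional invariant subspace of decaying charge modes, and no spectral gap separates it from the chaotic directions. A rare fluctuation can put a tangent vector near this subspace, or send it to high frequencies, where it might lose all its previous growth. We compare the solution with a perturbed copy that has a comparable law and almost the same future, but a different tangent vector. The difference of the two tangent vectors grows, so one of them grows. It follows that the tangent vector recovers within a time of order $(\log\nu)^3$, while the periods of growth last much longer.

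Positive exponents are known for Galerkin truncations of the stochastic Navier--Stokes equations \cite{BP}, for Lagrangian trajectories \cite{BBP2}, and for the noisy Hopf normal form \cite{CE,Bax}. A homoclinic tangle in deterministic Kolmogorov flow was recently obtained with computer assistance \cite{NS}. For the untruncated stochastic Navier--Stokes equations with power-law noise, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved that $\lambda_1>-\infty$, by showing that noise drives tangent vectors out of high frequencies. Proposition \ref{freq} below is a result of the same kind, with a different proof. Unique ergodicity of the projective process was proved in \cite{LLL,PR}. The authors of \cite{PR} describe positivity of the exponent as widely open for stochastic PDEs.

Section \ref{sec:inv} contains the moment bounds and the construction of the invariant measure. Section \ref{sec:rigid} treats the rigid film. In section \ref{sec:kick} we construct the perturbed copy and bound the frequency of tangent vectors. We prove \eqref{headline} in section \ref{sec:main}, and we treat weak noise in section \ref{sec:weak}.

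\section{Moment Bounds and the Invariant Measure}\label{sec:inv}

We write $\langle\cdot\rangle$ for the average over $\TT^2$ and normalize inner products accordingly. The Sobolev norm $\|\cdot\|_s$ and inner product $(\cdot,\cdot)_s$ are defined with the weight $[k]^s$, and we omit the index $s=0$. We denote by $\mathcal H^s$ the space of pairs $X=(q,u)$ in $H^s$ with $\langle q\rangle=0$ and $\na\cdot u=0$. We split
\[
u=U+v,\qquad U=\langle u\rangle .
\]
Let $\Le$ be the Leray projector, which preserves constants, and set
\begin{gather*}
\cA X=(\Lambda q,-\nu\Delta u),\qquad \cC X=(0,A\Le(q\na\Phi)),\\
2B(X,X')=\big(u\cdot\na q'+u'\cdot\na q,\ \Le(u\cdot\na u'+u'\cdot\na u+qRq'+q'Rq)\big).
\end{gather*}
Then \eqref{model} and its linearization read
\begin{gather}
dX+(\cA X+B(X,X)+\cC X)\,dt=(A\Delta\Phi,0)\,dt+A\sigma\,dW,\label{abstract}\\
\partial_t\Xi+\cA\Xi+2B(X,\Xi)+\cC\Xi=0.\label{linear}
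\end{gather}
The operator $2B(X,\cdot)$ is transport by $u$ plus terms of order zero. The standard product and commutator estimates give
\begin{equation}\label{bil}
\begin{gathered}
|(\ell,B(X,X'))|\le C\|\ell\|_3\|X\|\|X'\|,\qquad \|B(X,X')\|_{-1}\le C\|X\|_3\|X'\|,\\
\|B(X,X')\|_3\le C\|X\|_4\|X'\|_4,\qquad |(B(X,X),X)_3|\le C\|X\|_3^3,\\
|(B(X,\Xi),\Xi)_s|\le C\|X\|_4\|\Xi\|_s^2\qquad (s=-3,-1,0,3).
\end{gathered}
\end{equation}
For $s=0$ the last bound holds with $\|X\|_3$. The solution operator $J_{t_0,t}$ of \eqref{linear} therefore satisfies
\begin{equation}\label{Jbound}
\|J_{t_0,t}\|_{\mathcal H^s\to\mathcal H^s}\le\exp\Big(C\int_{t_0}^t(1+\|X\|_4)\Big)\qquad(s=-3,-1,0,3),
\end{equation}
with $C$ independent of $\nu$.

Global solutions exist and are pathwise unique \cite{AI2,AGI}; the value of the viscosity plays no role in those proofs. We use the phase space $\{q\in H^4,\ u\in H^5\}$, which is preserved in view of the estimates below. As in \cite{AI2,AGI}, these estimates are justified by viscous approximation. We write $\cL$ for the generator and $(\cF_t)$ for the filtration.

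\begin{prop}\label{moments}
For every $n\ge1$, each stationary solution obeys
\begin{equation}\label{mom}
\E\sup_{0\le t\le1}(\|q\|_4+\|v\|_5)^n\le C_n,\qquad \E\sup_{0\le t\le1}\|v\|_3^{12}\le C\nu^{-5}.
\end{equation}
The constants depend on $A$, on the $b_j$ and on a bound for $\|\Phi\|_6$, but not on $\nu$ or $\sigma$. For the solution with zero initial data, the first bound holds on every time interval of length one.
\end{prop}

\begin{pf}
The mean flow acts on $(q,v)$ by translation and drops out of all the estimates. The nonlinear Poincar\'e inequality $\langle q^7\Lambda q\rangle\ge c\|q\|_{L^8}^8$ of \cite{CGV} and the cancellation $(v\cdot\na v,\Delta v)=0$ give, for large $n$,
\begin{equation}\label{low}
\cL\|q\|_{L^8}^n\le-c\|q\|_{L^8}^n+C_n,\qquad \cL\|v\|_1^2\le-\|v\|_1^2+C(1+\|q\|_{L^8}^4).
\end{equation}
Let $\mathcal N=1+\|q\|_{L^8}+\|v\|_1$ and $\mathcal D=\|q\|_{9/2}+\|v\|_6$. By interpolation, the nonlinear terms in the evolution of $\|q\|_4^2+\|v\|_5^2$ are bounded by
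\begin{align*}
\|\na^jv\|_{L^\infty}\|q\|_{5-j}\|q\|_4&\le C\mathcal N^3\mathcal D^{\frac j5+\frac{2(9-j)}9}\qquad(1\le j\le4),\\
\|qRq\|_4\|v\|_6\le C\|q\|_{L^8}\|q\|_{17/4}\|v\|_6&\le C\mathcal N^3\mathcal D^{35/18},\\
\|\na v\|_{L^\infty}\|v\|_5^2&\le C\mathcal N^3\mathcal D^{9/5}.
\end{align*}
All powers of $\mathcal D$ are less than $2$, and the terms containing $\Phi$ are of lower order. Thus
\begin{equation}\label{high}
\cL(\|q\|_4^2+\|v\|_5^2)\le-c\mathcal D^2+C\mathcal N^C .
\end{equation}
The noise is additive, so we can take powers in \eqref{low} and \eqref{high} and add the results. For each $n$ this gives a function $\Psi\ge(\|q\|_4+\|v\|_5)^n$ with $\cL\Psi\le-c\Psi+C$. The first bound in \eqref{mom} follows, with the Burkholder--Davis--Gundy inequality used for the supremum.

Next, $\cL\|v\|_3^{2n}\le-2n\nu\|v\|_3^{2n}+C_n(1+\|q\|_4+\|v\|_4)^3\|v\|_3^{2n-2}$. Stationarity and H\"older's inequality give $\E\|v\|_3^{2n}\le C_n\nu^{-n}$. A second use of It\^o's formula gives $\E\sup_{[0,1]}\|v\|_3^{2n}\le C_n\nu^{1-n}$. We take $n=6$.
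\end{pf}

The mean flow is not damped by viscosity. It obeys
\begin{equation}\label{mean}
dU=-A\langle q\na\Phi\rangle\,dt+A\sigma\,d\langle W^u\rangle .
\end{equation}
To control it we add a cross term to the energy, as in the theory of hypocoercivity \cite{V}. Let
\[
\rho=q+A\Lambda\Phi,\qquad \cE=\tfrac12\big(\|\Lambda^{-1/2}\rho\|^2+\|u\|^2\big),\qquad H=A^2+\cE .
\]

\begin{prop}\label{lyapfun}
Assume \eqref{twod}. There are $\sigma_0>0$ and a function $V$ with $H/2\le V\le2H$ such that, for $\sigma\le\sigma_0$ and $2\le m\le1000$,
\begin{equation}\label{drift}
\cL V\le A^2\Big(-c\,\frac{\cE}H+C\sigma^2\Big),\qquad \cL V^m\le-cA^2V^{m-1}+CA^{2m}.
\end{equation}
The constants $\sigma_0,c,C$ do not depend on $A$ or $\nu$, and they are locally uniform in $\Phi\in H^6$.
\end{prop}

\begin{pf}
The electric force is $-qR\rho$, and $(u\cdot\na q,\Lambda^{-1}\rho)=-(qR\rho,u)$. Hence
\begin{equation}\label{energy}
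\cL\cE=-\|\rho\|^2-\nu\|\na v\|^2+c_WA^2\sigma^2,
\end{equation}
where $c_W$ depends only on the $b_j$. Let $I=(\rho,U\cdot\na\Lambda\Phi)$. The drift of $\rho$ is
\[
AU\cdot\na\Lambda\Phi-U\cdot\na\rho-v\cdot\na q-\Lambda\rho,
\]
and the drift of $U$ is $-A\langle\rho\na\Phi\rangle$. By \eqref{twod}, $\|U\cdot\na\Lambda\Phi\|^2\ge2c|U|^2$. Therefore
\begin{align*}
\cL I&\ge2cA|U|^2-C\big(|U|^2\|\rho\|+|U|(\|\rho\|+A)\|v\|+|U|\|\rho\|+A\|\rho\|^2\big)\\
&\ge cA|U|^2-C\frac HA\big(\|\rho\|^2+\|v\|^2\big).
\end{align*}
Set $V=H-\varepsilon AI/H$. Since $|I|\le CH$, we have $H/2\le V\le2H$ for small $\varepsilon$. In the energy norm, the first derivative of $V$ is $O(V^{1/2})$ and the second is $O(1)$. Differentiating the denominator of $AI/H$ produces the terms of \eqref{energy} multiplied by $O(1/A)$. For small $\varepsilon$ we obtain
\[
\cL V\le-\tfrac12\big(\|\rho\|^2+\|v\|^2\big)-c\varepsilon A^2\frac{|U|^2}H+CA^2\sigma^2 .
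\]
As $A^2\le H$, this implies the first inequality in \eqref{drift}. It\^o's formula then gives
\[
\cL V^m\le mA^2V^{m-1}\big(-c+cA^2/H+Cm\sigma^2\big),
\]
and the second inequality follows if $1000\,C\sigma_0^2\le c/2$.
\end{pf}

\begin{thm}\label{exist}
Assume \eqref{noise}, \eqref{twod} and $0<\sigma\le\sigma_0$. Then \eqref{model} has a unique invariant measure. The stationary solution obeys
\begin{equation}\label{tail}
\E\,V^{999}\le C,\qquad \E\sup_{0\le t\le1}\|X\|_4^{400}\le C,
\end{equation}
with $C$ independent of $\nu$ and $\sigma$.
\end{thm}

\begin{pf}
By Propositions \ref{moments} and \ref{lyapfun}, the time averages of the laws of the solution with zero data give uniformly small mass to the complements of large balls of $H^4\times H^5$. These balls are compact for the energy norm $|\cdot|_*$ of $H^{-1/2}\times L^2$, and solutions depend continuously on their data in that norm \cite{AI2}. The Krylov--Bogoliubov argument gives an invariant measure. The bounds \eqref{tail} follow from \eqref{mom}, \eqref{mean} and \eqref{drift}.

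For uniqueness we use asymptotic coupling as in \cite{GMR,AGI}. Let $\mu,\mu'$ be ergodic invariant measures, and let $\pi_n$ be the projection on frequencies $|k|\le n$. Let $X$ be stationary with law $\mu$. Let $X'$ start from $\mu'$ and solve \eqref{abstract} with the same noise and the additional force $n\pi_n(X-X')$. The coercive estimate in the proof of \cite[Theorem 1]{AI2} gives
\[
\frac d{dt}|X-X'|_*^2\le\Big(C\big(1+\|q\|_{L^4}^4+\|v\|_2^2\big)-\frac n2\Big)|X-X'|_*^2 .
\]
By the ergodic theorem, the difference decays exponentially, almost surely, if $n$ is large. The additional force is then square integrable in time. By Girsanov's theorem, the law of $X'$ is absolutely continuous with respect to that of the stationary solution with law $\mu'$. Comparing time averages of bounded $|\cdot|_*$-Lipschitz functions, we get $\mu=\mu'$.
\end{pf}

By \eqref{Jbound}, \eqref{tail} and Kingman's theorem, the limit \eqref{lyap} exists almost surely, and
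\begin{equation}\label{kingman}
\lambda_1=\lim_{t\to\infty}\frac1t\E\log\|J_{0,t}\|=\inf_{t>0}\frac1t\E\log\|J_{0,t}\| .
\end{equation}

\section{The Rigid Film}\label{sec:rigid}

Let $\Phi_0$ be a trigonometric polynomial obeying \eqref{twod}. The set $\cK$ of its nonzero wave vectors spans $\RR^2$. Let $\Pi$ be the orthogonal projection of $\mathcal H^0$ on the finite-dimensional space of pairs $Y=(q,U)$ in which $q$ has wave vectors in $\cK$ and $U$ is constant. The rigid film is the system
\begin{equation}\label{rigid}
dY=G(Y)\,dt+A\sigma\,\Pi dW,\qquad G(q,U)=\big(-U\cdot\na q-\Lambda q+A\Delta\Phi_0,\ -A\langle q\na\Phi_0\rangle\big).
\end{equation}
Its linearization has solution operator $\hat J_t$ and matrix
\begin{equation}\label{DG}
DG(q,U)(\theta,\xi)=\big(-U\cdot\na\theta-\xi\cdot\na q-\Lambda\theta,\ -A\langle\theta\na\Phi_0\rangle\big).
\end{equation}
We fix $\sigma\in(0,\sigma_0]$. The proof of Proposition \ref{lyapfun}, with $v=0$, gives a function $\hat V$ which satisfies \eqref{drift} for \eqref{rigid}. The system is elliptic. It therefore has a unique invariant measure, equivalent to Lebesgue measure, and under this measure
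\begin{equation}\label{rigidmom}
\E|Y/A|^4\le C\qquad\text{uniformly in } A.
\end{equation}

Suppose that $\cK$ lies on two orthogonal lines. Then \eqref{rigid} splits into two closed systems of the same form, each consisting of the charge modes on one line and the component of $U$ along that line. We call these the \emph{factors}. In all other cases the only factor is the whole system. We denote by $\lambda_*(A)$ the smallest of the top Lyapunov exponents of the factors.

\begin{prop}\label{fisher}
We have $\lambda_*(A)\to\infty$ as $A\to\infty$.
\end{prop}

\begin{pf}
We work in one factor, which we identify with $\RR^d$. Set $\kappa=1/A$ and replace $Y(t)$ by $\kappa Y(\kappa t)$. The system becomes
\[
dY=G_\kappa(Y)\,dt+\sigma\sqrt\kappa\,\Pi dW,\qquad G_\kappa=F+\kappa(\Delta\Phi_0-\Lambda q,\,0),
\]
where $F(q,U)=(-U\cdot\na q,-\langle q\na\Phi_0\rangle)$. Let $\lambda^+_\kappa$ and $\lambda^-_\kappa$ be its largest and smallest exponents. We must show that $\lambda_\kappa^+/\kappa\to\infty$. Since $\dv F=0$, the sum of all the exponents equals $-C\kappa$. Hence $(d-1)\lambda^+_\kappa\ge-C\kappa-\lambda_\kappa^-$. It is enough to reach a contradiction from the assumption that
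\begin{equation}\label{contra}
-\lambda^-_\kappa\le C\kappa\qquad\text{along a sequence }\kappa\to0 .
\end{equation}

\emph{Step 1. A Fisher information bound.} Covectors solve $\dot\omega=-DG_\kappa(Y)^T\omega$. Let $\mathcal Z$ be the drift of the process $(Y,\omega/|\omega|)$ on $\RR^d\times S^{d-1}$. For $|\omega|=1$, let $Q^*(Y,\omega)=-\omega\cdot DG_\kappa(Y)\omega$ be the logarithmic growth rate. The field induced on the sphere by a matrix $\mathsf M$ has divergence $\operatorname{tr}\mathsf M-d\,\omega\cdot\mathsf M\omega$. The two traces cancel, so
\[
\dv\mathcal Z=-d\,Q^* .
\]

Add $\varepsilon$ times the Laplacian of the sphere to the generator. The resulting elliptic process has a smooth positive stationary density $f$, whose $Y$ marginal does not depend on $\varepsilon$. As $\varepsilon\to0$, every weak limit of $f$ is stationary for the original process. By the ergodic theorem, the mean of $Q^*$ under such a limit is at most $-\lambda_\kappa^-$. We can thus fix $\varepsilon\le\kappa$ with $\int Q^*f\le-\lambda^-_\kappa+\kappa$.

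The density solves $\dv(\mathsf a\na f)=\dv(f\mathcal Z)$, where $\mathsf a$ is the diffusion matrix. We claim that
\begin{equation}\label{FI}
\int\frac{\mathsf a\na f\cdot\na f}f\le-\int f\dv\mathcal Z=d\int Q^*f .
\end{equation}
Let $\phi(0)=0$ and $\phi'(s)=s^{-1}\mathbf 1_{[\delta,1/\delta]}(s)$, and let $\psi(s)=\int_0^st\phi'(t)\,dt\le s$. We multiply the equation by $\chi(Y)\phi(f)$, where $\chi$ is a cutoff, and integrate by parts:
\[
\int\chi\phi'(f)\,\mathsf a\na f\cdot\na f\le-\int\chi\psi(f)\dv\mathcal Z+C_\delta\int\big(|\mathcal Z||\na\chi|+|\na^2\chi|\big)f .
\]
Using \eqref{rigidmom}, we let $\chi\to1$ and then $\delta\to0$. This proves \eqref{FI}.

In the $Y$ directions we have $\mathsf a\ge c\kappa$. By \eqref{contra}, \eqref{FI} and the Cauchy--Schwarz inequality, $\|\na_Yf\|_{L^1}\le C$ along the sequence. By \eqref{rigidmom}, a subsequence of these densities converges weakly to a probability measure $\pi$. This measure is invariant under the flow of
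\begin{equation}\label{cons}
\dot Y=F(Y),\qquad\dot\omega=-DF(Y)^T\omega,
\end{equation}
projected to $\RR^d\times S^{d-1}$. The flow is complete because $F$ conserves the energy. Moreover, translating $\pi$ by $h$ in the variable $Y$ changes it by at most $C|h|$ in total variation.

\emph{Step 2. The contradiction.} If $(q,U)$ solves $\dot Y=F(Y)$, then so does $(s^2q(st),sU(st))$. Differentiating at $s=1$, we find that $S(Y(t))+tF(Y(t))$ solves the linearized equation, where $S(q,U)=(2q,U)$. So does $F(Y(t))$. Along \eqref{cons}, the quantities
\[
\alpha=\omega\cdot F(Y),\qquad\beta=\omega\cdot S(Y)
\]
therefore obey $\dot\alpha=0$ and $\dot\beta=-\alpha$. On the invariant set $\{\alpha\ne0\}$, the ratio $\beta/\alpha$ does not depend on $|\omega|$ and decreases at unit speed. The Poincar\'e recurrence theorem gives $\pi(\alpha=0)=1$.

On the other hand, the values of $F$ span $\RR^d$. Indeed, the values at $U=0$ give all velocities, and the terms $U\cdot\na q$ give all charge modes. For each $\omega$ the polynomial $Y\mapsto\omega\cdot F(Y)$ is thus nonzero, and its zero set has Lebesgue measure zero. Every mollification of $\pi$ in $Y$ gives mass zero to $\{\alpha=0\}$. These mollifications converge to $\pi$ in total variation, so $\pi(\alpha=0)=0$. This is a contradiction.
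\end{pf}

We need growth for every initial direction. The following argument uses the non-random subspaces of Furstenberg and Kifer \cite{FK}. For a unit vector $y$, let $Q(Y,y)=y\cdot DG(Y)y$.

\begin{prop}\label{alldir}
Every stationary probability measure $\pi$ of the process $(Y(t),\hat J_ty/|\hat J_ty|)$ satisfies $\int Q\,d\pi\ge\lambda_*(A)$.
\end{prop}

\begin{pf}
We may assume that $\pi$ is ergodic. Let $\mathsf L(Y)$ be the set of vectors $y$ such that, for the solution starting from $Y$,
\[
\limsup_{t\to\infty}\frac1t\log|\hat J_ty|\le\int Q\,d\pi\qquad\text{almost surely}.
\]
This is a subspace, and by the ergodic theorem it is nonzero for almost every $Y$. The Markov property gives $\hat J_t\mathsf L(Y)\subset\mathsf L(Y(t))$ almost surely. The law of $Y(t)$ is equivalent to Lebesgue measure. Hence $\dim\mathsf L$ takes its maximal value almost everywhere, and for $Y$ at which it does so the inclusion is an equality.

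Fix such a $Y$ and an open ball containing it. On paths that stay in the ball, the law of \eqref{rigid} is equivalent to that of a non-degenerate Brownian motion. For almost every $Y'$ in the ball, the solution conditioned on $Y(t)=Y'$ thus stays in the ball with positive probability. On that event $|\hat J_t-\mathrm{Id}|\le Ct$, for $t\le1$. Letting $t\to0$ along a sequence, we get $\mathsf L(Y')=\mathsf L(Y)$ for almost every $Y'$. So $\mathsf L$ is almost everywhere constant. Differentiating at $t=0$ shows that it is invariant under all the matrices \eqref{DG}.

These matrices are affine in $(q,U)$. It follows that $\mathsf L$ is invariant under the maps sending $(\theta,\xi)$ to
\[
(\partial_1\theta,0),\qquad(\partial_2\theta,0),\qquad(\xi\cdot\na q,0),\qquad(\Lambda\theta,A\langle\theta\na\Phi_0\rangle),
\]
for every $q$ with wave vectors in $\cK$. The first two maps generate all real Fourier multipliers on the charge component. We deduce two facts. If an element of $\mathsf L$ has a nonzero charge mode $k$, then $\mathsf L$ contains both real charge modes with wave vectors $\pm k$, and it contains the velocity $k$. If an element of $\mathsf L$ has velocity $\xi$, then $\mathsf L$ contains the charge modes $k\in\cK$ with $k\cdot\xi\ne0$.

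Join $k,k'\in\cK$ when $k\cdot k'\ne0$. The connected components of this graph correspond to the factors. Therefore $\mathsf L$ contains a whole factor, and the top exponent of that factor is at most $\int Q\,d\pi$.
\end{pf}

\begin{prop}\label{block}
For every $\lambda<\lambda_*(A)$ there are $\varepsilon>0$ and an integer $T\ge1$ such that, for every initial state $Y(0)$ and every unit vector $y$,
\begin{equation}\label{blockeq}
\E\Big[\log|\hat J_Ty|-\varepsilon\hat V^2(Y(T))+\varepsilon\hat V^2(Y(0))\Big]\ge\lambda T .
\end{equation}
\end{prop}

\begin{pf}
Here $A$ is fixed, and $\cL\hat V^2\le-c\hat V+C_1$. Choose $\varepsilon$ with $\varepsilon C_1<\lambda_*(A)-\lambda$, and let $g=Q+\varepsilon(c\hat V-C_1)$. Since $|Q|\le C\hat V^{1/2}$, the function $g$ is bounded below and has compact sublevel sets.

The left side of \eqref{blockeq} is at least $T\int g\,d\pi_T$, where $\pi_T$ is the average over $[0,T]$ of the laws of $(Y(t),\hat J_ty/|\hat J_ty|)$. Suppose that for every $T$ the inequality fails for some initial data. The corresponding measures $\pi_T$ are tight. Any limit $\pi$ is stationary and obeys $\int g\,d\pi\le\lambda$. This contradicts Proposition \ref{alldir}.
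\end{pf}

\section{Perturbation of Tangent Vectors}\label{sec:kick}

In this section and the next, $\Phi_0$, $\sigma$ and $A$ are fixed, $\nu$ is large, and the smooth potential $\Phi$ satisfies
\begin{equation}\label{near}
\|\Phi-\Phi_0\|_6\le\nu^{-1}.
\end{equation}
Constants do not depend on $\nu$ or $\Phi$. We define the frequency $M(\Xi)\ge1$ of a nonzero tangent vector $\Xi=(\theta,\xi)$ by
\[
M(\Xi)^2=1+\frac{(\cA\Xi,\Xi)}{\|\Xi\|^2}.
\]
Note that $\|\Xi\|_{1/2}\le M(\Xi)\|\Xi\|$.

Let $\Xi$ solve \eqref{linear} with data in $\mathcal H^3$, and suppose that $\|X\|_4\le K$, where $K\ge1$. We claim that
\begin{equation}\label{logconv}
\Big|\frac d{dt}\log\|\Xi\|+M^2\Big|\le CK,\qquad\frac d{dt}M^2\le CK^2M^2 .
\end{equation}
The first bound follows from \eqref{bil}. The second is the usual estimate of the Dirichlet quotient \cite{BT}. Write $\partial_t\Xi=-\cA\Xi-(u\cdot\na\theta,0)+\mathcal R$, where $\|\mathcal R\|\le CKM\|\Xi\|$. At a time when $\|\Xi\|=1$, set $\Gamma=(\cA+1-M^2)\Xi$. Then
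\[
\frac d{dt}M^2=-2\|\Gamma\|^2-2(\Lambda\theta,u\cdot\na\theta)+2(\Gamma,\mathcal R),
\]
and we use $|(\Lambda\theta,u\cdot\na\theta)|\le CK\|\theta\|_{1/2}^2$. In particular, a nonzero solution never vanishes.

We now construct the perturbed copy of a solution. Its low modes are prescribed and its high modes are left to the dissipation, a device that comes from the ergodic theory of the Navier--Stokes equations \cite{EMS}.

\begin{prop}\label{kick}
There are constants $K_0$ and $n_0$ with the following property. Let $K\ge K_0$ and $\tau=K^{-3}$. Let $(X,\Xi)$ solve \eqref{abstract}--\eqref{linear} with deterministic data, where $\Xi(0)\in\mathcal H^3$, $\|\Xi(0)\|=1$ and $M(\Xi(0))\le M$. Then there is an adapted process $(\tilde X,\tilde\Xi)$ with the same initial data such that:
\begin{enumerate}
\item[(i)] $\tilde\Xi$ solves \eqref{linear} along $\tilde X$, and $\tilde X$ solves \eqref{abstract} for $t\ge\tau$;
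\item[(ii)] for every measurable set $\mathcal S$ of paths,
\[
\PP\big((\tilde X,\tilde\Xi)\in\mathcal S\big)^2\le e\,\PP\big((X,\Xi)\in\mathcal S\big);
\]
\item[(iii)] on the event $\{\sup_{[0,\tau]}\|X\|_4\le K\}$, the vector $D=\tilde\Xi(\tau)-\Xi(\tau)$ obeys
\[
\|\Pi D\|\ge(\nu KM)^{-n_0},\qquad\|D\|_{-1}\le CM^6\|\Pi D\|,
\]
and $\|\tilde X(\tau)-X(\tau)\|_3\le e^{-\nu}$.
\end{enumerate}
\end{prop}

\begin{pf}
\emph{Step 1. The direction of the perturbation.} For a scalar function $\ell$, put $\ell_0=(\ell,0)$. Integration by parts gives
\[
2(\ell_0,B(h,\Xi))=-(h,T_\ell\Xi),\qquad T_\ell(\theta,\xi)=(\xi\cdot\na\ell,\ \Le(\theta\na\ell)).
\]
For $\ell=e^{ik\cdot x}$, the operator $T_\ell$ shifts the wave vector $m$ to $m+k$. It multiplies the modulus of a charge mode by $|k\times m|/|m+k|$, or by $|k|$ if $m=-k$. It multiplies the modulus of a velocity mode $m\ne0$ by $|k\times m|/|m|$. It sends a constant velocity $\xi$ to a mode of modulus $|k\cdot\xi|$.

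Choose linearly independent $k',k''\in\cK$. Then $\max(|k'\times m|,|k''\times m|)\ge c|m|$. It follows that $\|T_\ell\Xi(0)\|\ge2c_0$ for one of the four functions
\[
\ell=\cos(k'\cdot x),\quad\sin(k'\cdot x),\quad\cos(k''\cdot x),\quad\sin(k''\cdot x),
\]
where $c_0>0$ depends only on $k',k''$. For this choice, $\ell_0$ lies in the range of $\Pi$. We also have $\|T_\ell\Xi(0)\|_{1/2}\le CM$. Truncating and normalizing $T_\ell\Xi(0)$, we obtain a trigonometric polynomial $h$ with frequencies at most $CM^2$ such that
\begin{equation}\label{hchoice}
\|h\|=1,\qquad(h,T_\ell\Xi(0))\ge c_0 .
\end{equation}

\emph{Step 2. The perturbed solution.} Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and set
\[
\eta=(\nu KM)^{-10},\qquad n=\eta^{-3},\qquad a=\eta^{3\gamma+3},\qquad\zeta(t)=a\chi(t/\eta)h .
\]
Until time $\tau$, or until $\|X\|_4$ first exceeds $K$ if this happens earlier, we set $\tilde X=X+Z$ with $Z=\zeta+z$, where
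\[
\partial_tz+\cA z+(1-\pi_n)\big(2B(X,Z)+B(Z,Z)+\cC Z\big)=0,\qquad z(0)=0 .
\]
As long as $\|z\|_3\le1$, the estimates \eqref{bil} give
\[
\frac d{dt}\|z\|_3\le-(n-CK)\|z\|_3+CK\|\zeta\|_4 .
\]
Since $\|h\|_4\le CM^8$, a continuity argument yields, for large $K_0$,
\begin{equation}\label{zbound}
\|z(t)\|_3\le CKM^8a\,n^{-1}e^{-n(t-\eta)_+/2}.
\end{equation}
This implies the last assertion in (iii).

The process $\tilde X$ solves \eqref{abstract} with the additional adapted force
\[
g=(\partial_t+\cA)\zeta+\pi_n\big(2B(X,Z)+B(Z,Z)+\cC Z\big).
\]
After the stopping time we continue $\tilde X$ with $g=0$. We define $\tilde\Xi$ by (i). The force has frequencies at most $n$, and $\|g\|\le Ca\eta^{-2}$. By \eqref{noise},
\[
\int_0^\infty\sum_j\frac{(g,e_j)^2}{(A\sigma b_j)^2}\,dt\le Cn^{2\gamma}a^2\eta^{-4}=C\eta^2\le1 .
\]
Girsanov's theorem, pathwise uniqueness and the Cauchy--Schwarz inequality give (ii).

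\emph{Step 3. The tangent vectors.} We work on the event in (iii). On $[0,\tau]$ we have $\|\tilde\Xi\|\le C$, and the equation gives $\|\tilde\Xi(t)-\Xi(0)\|_{-2}\le C(\nu+K)t$. By Duhamel's formula,
\begin{equation}\label{duh}
D=-2\int_0^\tau J_{t,\tau}B(Z,\tilde\Xi)\,dt .
\end{equation}
From \eqref{bil}, \eqref{Jbound} and \eqref{zbound} we get $\|D\|_{-1}\le CM^6a\eta$.

The function $J_{t,\tau}^*\ell_0-\ell_0$ solves the adjoint equation with zero final data and a source of size $CK$ in $\mathcal H^3$. The source does not contain $\nu$, because $\ell_0$ has no velocity component. The bound \eqref{Jbound} with $s=-3$ gives $\|J^*_{t,\tau}\ell_0-\ell_0\|_3\le CK\tau$.

We pair \eqref{duh} with $\ell_0$. We then replace $Z$ by $\zeta$, the covector $J^*_{t,\tau}\ell_0$ by $\ell_0$, and $\tilde\Xi(t)$ by $\Xi(0)$, in this order. The result is
\[
(\ell_0,D)=a\eta\Big[(h,T_\ell\Xi(0))+O\big(KM^8n^{-1}+K\tau+M^4(\nu+K)\eta\big)\Big].
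\]
The error is $O(1/K)$. By \eqref{hchoice}, $\|\Pi D\|\ge c_0a\eta/2$ for large $K_0$. This proves (iii).
\end{pf}

From now on $X$ is the stationary solution, and $\Xi$ is the solution of \eqref{linear} whose initial value is a constant velocity field of norm one. We write $M(t)=M(\Xi(t))$, so that $M(0)=1$, and we set
\[
L=\lceil\log\nu\rceil .
\]

\begin{prop}\label{freq}
For large $\nu$ and all integers $j\ge0$ and $K\ge L$,
\begin{equation}\label{Mtail}
\PP(M(j)>K^3)\le CK^{-400}.
\end{equation}
Moreover, $\sup_{t\ge0}\E M(t)^4\le CL^{12}$.
\end{prop}

\begin{pf}
Let $\tau=K^{-3}$. We say that an interval $[t,t+\tau]$ \emph{fails} if $\|X\|_4\le K$ on it and
\[
\|\Xi(t+\tau)\|<\tfrac12(\nu KM(t))^{-n_0}\|\Xi(t)\| .
\]
We claim that, given $\cF_t$, the probability of failure is at most $1-c_1$, where $c_1=1/(16e)$. This is clear if the bound on $X$ has conditional probability less than $1/2$. Otherwise we apply Proposition \ref{kick} at time $t$. By (iii), one of $\Xi$ and $\tilde\Xi$ violates the displayed inequality with conditional probability at least $1/4$. The claim follows from (ii).

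Consider the event on which $M(j)\le e^K$ and $\|X\|_4\le K$ on $[j,j+1]$. By \eqref{logconv}, $\log M\le CK^2$ on this interval. Divide $[j+1-K^{-2},j+1]$ into $K$ intervals of length $\tau$. The probability that they all fail is at most $(1-c_1)^K$.

If one of them does not fail, then $\log\|\Xi\|$ drops by at most $CK^2$ on it, because $\log\nu\le K$. The first bound in \eqref{logconv} provides a time in that interval at which $M^2\le CK^5$. The second bound then gives $M(j+1)^2\le CK^5\le K^6$. Using \eqref{tail}, we have proved that
\[
\PP(M(j+1)>K^3)\le\PP(M(j)>e^K)+CK^{-400}.
\]
We iterate backwards in $j$, replacing $K$ by $\lfloor e^{K/3}\rfloor$ at each step. The error terms are summable and $M(0)=1$, so \eqref{Mtail} follows.

The same argument applies on $[j,t]$ for any $t\in[j+1,j+2]$, so \eqref{Mtail} holds at all real times $t\ge1$. For $t<1$ we start from $M(0)=1$. The argument applies on $[0,t]$ if $t\ge K^{-2}$, and if $t<K^{-2}$ then \eqref{logconv} gives $M(t)\le C$ whenever $\sup_{[0,1]}\|X\|_4\le K$. Integrating the tail bound, we obtain the fourth moment.
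\end{pf}

\section{Positivity of the Top Lyapunov Exponent}\label{sec:main}

Assume that $\lambda_*(A)>0$, and fix $\lambda,\delta>0$ with $\lambda+2\delta<\lambda_*(A)$. Let $T$ and $\varepsilon$ be given by Proposition \ref{block} for the rate $\lambda+2\delta$. We set
\[
K=L^{1/8},\qquad N=L^{10}.
\]
For $t_0\ge0$, let $\cG(t_0)$ be the event that
\[
\|X\|_4\le K\quad\text{and}\quad\|v\|_3\le\nu^{-1/3}\qquad\text{on }[t_0,t_0+2N].
\]
By \eqref{mom} and \eqref{tail},
\begin{equation}\label{good}
\PP(\cG(t_0)^c)\le CN(K^{-400}+\nu^{-1})\le CL^{-40}.
\end{equation}

For a tangent vector $(\theta,\xi)$ we write
\[
y=\Pi(\theta,\xi),\qquad w=\xi-\langle\xi\rangle,\qquad r=\|\theta\|_{-1}+\nu^{-1/2}\|w\|_{-1}.
\]
Consider any solution of \eqref{linear} on the event $\cG(t_0)$. Transport by $U$ preserves Sobolev norms, and $|(v\cdot\na\theta,\theta)_{-1}|\le C\|v\|_3\|\theta\|_{-1}^2$. Hence
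\begin{align*}
\frac d{dt}\|\theta\|_{-1}&\le(-1+C\nu^{-1/3})\|\theta\|_{-1}+CK(|y|+\|w\|_{-1}),\\
\frac d{dt}\|w\|_{-1}&\le-\nu\|w\|_{-1}+CK(|y|+\|w\|_{-1}+\|\theta\|_{-1}).
\end{align*}
For large $\nu$ this gives
\begin{equation}\label{req}
\dot r+\tfrac12r+\tfrac12\nu^{1/2}\|w\|_{-1}\le CK|y| .
\end{equation}

Next we apply $\Pi$ to \eqref{abstract} and \eqref{linear}, and we use \eqref{near}. The process $\Pi X$ solves \eqref{rigid} up to a drift of size $CK\nu^{-1/3}$. The terms missing from \eqref{DG} are $\Pi(v\cdot\na\theta+w\cdot\na q,0)$ and $A\langle\theta\na(\Phi-\Phi_0)\rangle$, so
\begin{equation}\label{yeq}
|\dot y-DG(\Pi X)y|\le C\nu^{-1/3}r+CK\|w\|_{-1}.
\end{equation}

Let $[t_1,t_1+T]\subset[t_0,t_0+2N]$. Let $Y$ be the solution of \eqref{rigid} with $Y(t_1)=\Pi X(t_1)$ and the same noise, and let $\hat y$ solve its linearization with $\hat y(t_1)=y(t_1)$. On this interval, \eqref{req}, \eqref{yeq} and Gronwall's inequality give
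\[
|y(t)|+r(t)+\nu^{1/2}\int_{t_1}^t\|w\|_{-1}\le e^{CK}\big(|y(t_1)|+r(t_1)\big).
\]
A second use of Gronwall's inequality gives
\begin{equation}\label{compare}
|\Pi X-Y|\le e^{CK}\nu^{-1/3},\qquad|y-\hat y|\le e^{CK}\nu^{-1/3}\big(|y(t_1)|+r(t_1)\big).
\end{equation}
Here $e^{CK}=\nu^{o(1)}$, and $e^{-CK}|y(t_1)|\le|\hat y|\le e^{CK}|y(t_1)|$. Consequently, if $r(t_1)\le\nu^{1/5}|y(t_1)|$, then on $[t_1,t_1+T]$ we have
\begin{equation}\label{incone}
|y-\hat y|\le\nu^{-1/9}|\hat y|,\qquad e^{-CK}\le\frac{|y|}{|y(t_1)|}\le e^{CK},\qquad r\le r(t_1)+e^{CK}|y(t_1)| .
\end{equation}

The next proposition shows that vectors in the cone $\{r\le\nu^{1/6}|y|\}$ grow for a long time.

\begin{prop}\label{growth}
Let $t_0\ge0$, and let $D$ be an $\cF_{t_0}$-measurable tangent vector. Outside an event of probability at most $CL^{-40}$, the following holds: if $D$ obeys $r\le\nu^{1/6}|y|$, then
\[
\|\Pi J_{t_0,t_0+t}D\|\ge e^{\lambda t-L}\|\Pi D\|\qquad\text{for all }0\le t\le N .
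\]
\end{prop}

\begin{pf}
We may take $t_0=0$ and $D\ne0$. Let $y_j,r_j$ be the values of $y,r$ for $J_{0,jT}D$. Let $\Gamma_j$ be the random variable inside the expectation in \eqref{blockeq}, for the rigid film started at time $jT$ from $\Pi X(jT)$, with direction $y_j/|y_j|$. If $y_j=0$ we use any fixed direction.

Then $\E(\Gamma_j\mid\cF_{jT})\ge(\lambda+2\delta)T$. By \eqref{tail} and by \eqref{drift} for $\hat V^{800}$, we also have $\E|\Gamma_j|^{400}\le C$. For $i<j$, Burkholder's inequality gives
\[
\PP\Big(\sum_{l=i}^{j-1}\Gamma_l<(\lambda+\delta)T(j-i)-L^{2/3}\Big)\le\frac{C(j-i)^{200}}{(j-i+L^{2/3})^{400}}\le CL^{-400/3}.
\]
We discard these events for all $i<j\le N$, and we discard $\cG(0)^c$. The total probability discarded is at most $CL^{-40}$.

We prove by induction that $r_j\le\nu^{1/5}|y_j|$ for $jT\le N$. Suppose this holds for all indices less than $j$. By \eqref{compare} and \eqref{incone}, for $l<j$,
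\[
\log\frac{|y_{l+1}|}{|y_l|}\ge\Gamma_l+\varepsilon\hat V^2\big(\Pi X((l+1)T)\big)-\varepsilon\hat V^2\big(\Pi X(lT)\big)-\delta T .
\]
The terms with $\hat V^2$ telescope, and $\hat V^2(\Pi X)\le CK^4=CL^{1/2}$. Therefore
\begin{equation}\label{ygrow}
|y_j|\ge e^{\lambda T(j-i)-2L^{2/3}}|y_i|\qquad(0\le i\le j).
\end{equation}
By \eqref{req}, \eqref{incone} and \eqref{ygrow},
\[
r_j\le r_0+CK\sup_{[0,jT]}|y|\le\big(\nu^{1/6}+e^{CK}\big)e^{2L^{2/3}}|y_j|\le\nu^{1/5}|y_j| .
\]
This closes the induction. The conclusion follows from \eqref{ygrow} with $i=0$, and from \eqref{incone} at the intermediate times.
\end{pf}

The vector $\Xi$ returns to the cone in a much shorter time.

\begin{prop}\label{entry}
Let $t_0\ge0$ be an integer. Outside an event of probability at most $CL^{-39}$, there is an integer $s\in[t_0,t_0+L^3]$ at which $\Xi$ obeys $r\le\nu^{1/6}|y|$.
\end{prop}

\begin{pf}
Let $t_i=t_0+iL^2$. For $0\le i<L$, consider the event
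\[
E_i=\big\{\|\Pi\Xi(t_{i+1})\|\ge2\|\Xi(t_i)\|\big\}.
\]
On $E_i\cap\cG(t_0)$ there is a time in $[t_i,t_{i+1}]$ at which $r\le\nu^{1/7}|y|$. Otherwise $r$ would decrease on this interval by \eqref{req}, and we would have $|y(t_{i+1})|<r(t_i)\le2\|\Xi(t_i)\|$. By \eqref{incone}, $r\le\nu^{1/6}|y|$ at the first integer that is not smaller than this time. So it suffices to show that some $E_i$ occurs.

If $M(t_i)\le L^3$, we apply Proposition \ref{kick} at time $t_i$, conditionally on $\cF_{t_i}$. We obtain a copy $(\tilde X,\tilde\Xi)$ and a vector $D_i=(\tilde\Xi-\Xi)(t_i+\tau)$. If $M(t_i)>L^3$, we set $D_i=0$. Let $\mathcal B_i$ be the union of $\cG(t_i)^c$, the event $\{M(t_i)>L^3\}$, and the exceptional event of Proposition \ref{growth} for $D_i$ at time $t_i+\tau$. By \eqref{Mtail} and \eqref{good}, $\PP(\mathcal B_i)\le CL^{-40}$.

Outside $\mathcal B_i$, Proposition \ref{kick}(iii) gives
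\[
\|D_i\|_{-1}\le CL^{18}\|\Pi D_i\|,\qquad\|\Pi D_i\|\ge e^{-CL}\|\Xi(t_i)\| .
\]
Thus $D_i$ lies in the cone, and Proposition \ref{growth} gives
\[
\|\Pi J_{t_i+\tau,t_{i+1}}D_i\|\ge e^{\lambda L^2/2}\|\Xi(t_i)\| .
\]
On $[t_i+\tau,t_{i+1}]$, the processes $X$ and $\tilde X$ solve the same equation. By \eqref{bil} and Gronwall's inequality, $\|\tilde X-X\|_3\le e^{-\nu+CKL^2}$ there. Duhamel's formula, as in \eqref{duh}, then yields
\[
\big\|\tilde\Xi(t_{i+1})-\Xi(t_{i+1})-J_{t_i+\tau,t_{i+1}}D_i\big\|_{-1}\le e^{-\nu+CKL^2}\|\Xi(t_i)\| .
\]
For large $\nu$ it follows that, outside $\mathcal B_i$, one of $\Xi$ and $\tilde\Xi$ satisfies the inequality defining $E_i$.

Let $\Omega_i=\{\PP(\mathcal B_i\mid\cF_{t_i})\le1/2\}$. On $\Omega_i$, Proposition \ref{kick}(ii) gives $\PP(E_i\mid\cF_{t_i})\ge c_1=1/(16e)$. Markov's inequality gives $\PP(\Omega_i^c)\le2\PP(\mathcal B_i)$. Since $E_i\in\cF_{t_{i+1}}$,
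\[
\PP\Big(\bigcap_{i<L}E_i^c\Big)\le(1-c_1)^L+\sum_{i<L}\PP(\Omega_i^c)\le CL^{-39}.
\]
\end{pf}

We can now prove the main result.

\begin{thm}\label{main}
Let the noise obey \eqref{noise}, and let $\Phi_0$ be a trigonometric polynomial obeying \eqref{twod}. There is $\sigma_0>0$ with the following property. For every $\sigma\in(0,\sigma_0]$ and every $\lambda_0>0$ there is $A_0$, and for every $A\ge A_0$ there is $\nu_0$, such that if $\nu\ge\nu_0$ and $\Phi$ is smooth with $\|\Phi-\Phi_0\|_6\le1/\nu$, then \eqref{model} has a unique invariant measure and
\[
\lambda_1\ge\lambda_0 .
\]
\end{thm}

\begin{pf}
The invariant measure is given by Theorem \ref{exist}. By Proposition \ref{fisher}, we can choose $A_0$ so that $\lambda_*(A)>\lambda_0+1$ for $A\ge A_0$. We apply the results of this section with $\lambda=\lambda_0+1$.

Let $\Theta=M^2+C(1+\|X\|_4)$. By \eqref{logconv}, \eqref{tail} and Proposition \ref{freq},
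\[
\frac d{dt}\log\|\Xi\|\ge-\Theta,\qquad\E\,\Theta(t)^2\le CL^{12}.
\]
Fix an integer $t_0\ge0$. Let $\mathcal B$ be the union of the exceptional event of Proposition \ref{entry} and, for all integers $s\in[t_0,t_0+L^3]$, of the events $\{M(s)>L^3\}$ and the exceptional events of Proposition \ref{growth} for $\Xi(s)$ at time $s$. Then $\PP(\mathcal B)\le CL^{-37}$.

Outside $\mathcal B$, let $s$ be the time given by Proposition \ref{entry}. The cone condition and the interpolation inequality $\|\Xi\|^3\le\|\Xi\|_{-1}\|\Xi\|_{1/2}^2$ give
\[
\|\Pi\Xi(s)\|\ge c\nu^{-1}\|\Xi(s)\|_{-1}\ge c\nu^{-1}L^{-6}\|\Xi(s)\| .
\]
By Proposition \ref{growth}, outside $\mathcal B$ we have
\[
\log\frac{\|\Xi(t_0+N)\|}{\|\Xi(t_0)\|}\ge\lambda(N-L^3)-CL-\int_{t_0}^{t_0+L^3}\Theta\,dt .
\]
On $\mathcal B$ we use the lower bound $-\int_{t_0}^{t_0+N}\Theta\,dt$. Taking expectations and using the Cauchy--Schwarz inequality, we get
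\[
\E\log\frac{\|\Xi(t_0+N)\|}{\|\Xi(t_0)\|}\ge\lambda N-CL^9-CNL^6\,\PP(\mathcal B)^{1/2}\ge\Big(\lambda-\frac CL\Big)N .
\]
We sum over $t_0=0,N,2N,\dots$ and use \eqref{kingman}. This gives $\lambda_1\ge\lambda-C/L$, which is at least $\lambda_0$ for large $\nu$.
\end{pf}

\begin{rem}
Trigonometric polynomials obeying \eqref{twod} are dense in $C^\infty(\TT^2)$. Hence every potential in an open and dense subset of $C^\infty(\TT^2)$ produces chaos for suitable $A$, $\sigma$ and $\nu$.
\end{rem}

\begin{rem}
The noise on the mean velocity is used in Proposition \ref{fisher}. The differential of the conserved quantity $|U|^2/2+\langle q\Phi_0\rangle$ annihilates $F$ and does not depend on $q$, so regularity in $q$ alone would not give a contradiction. We do not treat noise with zero spatial mean.
\end{rem}

\section{Weak Noise Case}\label{sec:weak}

Without noise, the energy $\cE$ decreases along solutions by \eqref{energy}, and it vanishes only at the rest state $X_*=(-A\Lambda\Phi,0)$. Weak noise does not destroy the stability of this state.

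\begin{thm}\label{weak}
Assume \eqref{noise}, let $\Phi$ be a smooth potential obeying \eqref{twod}, and fix $A,\nu\ge1$. Then $\limsup_{\sigma\to0}\lambda_1<0$.
\end{thm}

\begin{pf}
Let $J^0_t$ be the semigroup of the linearization at $X_*$, which reads
\[
\partial_t\theta=-\Lambda\theta+A\,\xi\cdot\na\Lambda\Phi,\qquad\partial_t\xi=\nu\Delta\xi+A\,\Le(\Lambda\Phi\,R\theta).
\]
Its solutions obey
\[
\frac12\frac d{dt}\big(\|\Lambda^{-1/2}\theta\|^2+\|\xi\|^2\big)=-\|\theta\|^2-\nu\|\na\xi\|^2 .
\]
An eigenvector whose eigenvalue has nonnegative real part must therefore have $\theta=0$ and $\xi$ constant. Then $\xi\cdot\na\Lambda\Phi=0$, and \eqref{twod} forces $\xi=0$. The dissipation makes $J^0_t$ compact on $\mathcal H^0$ for $t>0$, so its spectral radius is less than one. We fix $T$ with $\|J^0_T\|\le1/2$.

The first inequality in \eqref{drift} gives $\E(\cE/H)\le C\sigma^2$ for the stationary solution. By \eqref{energy} and Doob's inequality, $\sup_{[0,T]}\cE\to0$ in probability as $\sigma\to0$. Interpolation with \eqref{tail} shows that $\sup_{[0,T]}\|X-X_*\|_3\to0$ in probability. We also have
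\[
|(B(X-X_*,\Xi),\Xi')|\le C\|X-X_*\|_3\|\Xi\|_{1/2}\|\Xi'\|_{1/2},
\]
and the dissipation controls solutions of \eqref{linear} in $L^2(0,T;\mathcal H^{1/2})$. An energy estimate for the difference of the two linearized equations gives $\|J_{0,T}-J^0_T\|\to0$ in probability.

By \eqref{Jbound} and \eqref{tail}, the positive part of $\log\|J_{0,T}\|$ is uniformly integrable. We conclude from \eqref{kingman} that $\limsup_{\sigma\to0}\lambda_1\le-T^{-1}\log2$.
\end{pf}

For the values of $A$ and $\nu$ given by Theorem \ref{main}, the top Lyapunov exponent therefore takes both signs as $\sigma$ ranges over $(0,\sigma_0]$, although the invariant measure is unique throughout that range.

\end{document}
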